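# The equivariant Tamagawa invariant $T\Omega(L/K,1)$ for some totally real fields

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Refining the conjecture of Bloch and Kato, Burns and Flach [4] attached to each Galois extension of number fields $L/K$, with group $G$, invariants $T\Omega(L/K,r)\in K_0(\mathbf Z[G],\mathbf R)$ of the Tate motives $h^0(\mathrm{Spec}\,L)(r)$. They conjectured that these vanish. The invariant $T\Omega^{loc}(L/K,1)$, which Snaith [25] evaluated for some quaternion fields, tests only whether the cases $r=0$ and $r=1$ are compatible with the functional equation. This paper evaluates $T\Omega(L/K,1)$ itself. The main result (Theorem 7.1) is the following.

*If $L$ is totally real and every character of $G$ is an integral combination of permutation characters, then $T\Omega(L/K,1)=0$.*

This covers every totally real extension with symmetric Galois group, at every prime. It follows that each finite group is the Galois group of an extension for which the conjecture holds.

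The conjecture is known when $L$ is abelian over $\mathbf Q$ [5]. Burns [3] and Johnston and Nickel [18] obtained the $p$-part of the statement above under three hypotheses: $p$ is odd, Iwasawa's $\mu$-invariant vanishes, and Leopoldt's conjecture holds for $L$ at $p$. The second was removed in [19] when the Sylow $p$-subgroups are abelian. The third remained even for $S_3$-extensions of $\mathbf Q$, where it was checked field by field in the appendix to [18]. It enters through Colmez's residue formula [10], which reads $0=0$ when Leopoldt's conjecture fails. Our main new ingredient is a class number formula (Theorems 4.2 and 5.3) which keeps its content in that case.

Several ideas are borrowed. The shape of Theorem 4.2 is modelled on Gross's refined class number formula [17], and the local cocycles in its proof are those of Dasgupta and Spieß [13]. Shintani's generating function is viewed as a Čech class in [1]. The passage from abelian to non-abelian groups by congruences is the strategy of Ritter and Weiss [23] and Kakde [20]. Auxiliary tame extensions are used to avoid degeneracies in [27] and [2].

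In §2 we recall the Hom-description and give a criterion for a function to be a determinant. In §3 we describe $T\Omega(L/K,1)$ and a $p$-adic companion $u$ which comes from Iwasawa theory. In §4 and §5 we show that the two agree on permutation characters. In §6 we show that $u$ is a determinant, and §7 combines these results.

## 2 Relative K-groups of group-rings

**2.1** *The Hom-description*

For a finite group $G$, the group $K_0(\mathbf Z[G],\mathbf Q)$ is the direct sum of the groups
$$K_0(\mathbf Z_p[G],\mathbf Q_p)\cong \mathrm{Hom}_{\Omega_{\mathbf Q_p}}(R(G),\overline{\mathbf Q}_p^{\,*})/\mathrm{Det}(\mathbf Z_p[G]^*)$$
([25] §2.3), where $\Omega$ denotes an absolute Galois group. Fix a prime $p$, possibly $2$. Let $E/\mathbf Q_p$ be a finite unramified extension, with integers $O$, residue field $\mathbf F$ and Frobenius $\sigma$. For an $\Omega_E$-equivariant function $v$ on $R(G)$ and $V\subseteq G$, define $v_V\in E[V^{ab}]^*$ by $\psi(v_V)=v(\mathrm{Ind}_V^G\psi)$.

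**2.2** *Bases and torsion*

A *basis* of a perfect complex is a trivialisation of the associated virtual module ([4] §2), for example the one given by ordered bases of the terms of a free complex. If $C$ becomes acyclic over some larger ring, a basis $b$ determines its torsion $\tau(C,b)\in K_1$. We normalise this so that multiplication by $\theta$, from degree 1 to degree 2, has torsion $\theta$. The ratio of two bases is normalised by $\tau(C,e)=[e:b]\,\tau(C,b)$. Elements of $K_1$ are identified with their images under Det.

For a free complex $P^1\to P^2\to R$ over a commutative ring, with $x_1,\dots,x_r$ the basis of $P^1$, we have
$$\det(\partial x_1,\dots,\partial x_r,y)=\pm\,\tau\cdot\partial y\qquad(y\in P^2),\tag{1}$$
with a sign depending only on $r$.

**2.3** *Burnside congruences*

Let $P$ be a finite $p$-group, $U$ a normal subgroup, $\Pi=P/U$ and $A=U^{ab}$. Let $\tilde B$ be the ring of conjugation-equivariant families $(x_H)_{H\subseteq\Pi}$ with $x_H\in O[A^H]$. A finite $\Pi$-set $Y$ with an equivariant weight $a:Y\to A$ has *marks* $x_H=\sum_{y\in Y^H}a(y)$. Their $O$-span $B$ is a subring of $\tilde B$. It is local because $|Y^H|\equiv|Y|$ modulo $p$.

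Counting the points with stabiliser exactly $H$ shows that $x\in\tilde B$ lies in $B$ if and only if, for every $H$,
$$\sum_{H\subseteq H'\subseteq N(H)}\mu(H'/H)\,x_{H'}\in \mathrm{tr}_{N(H)/H}\,O[A^H].\tag{2}$$
Here $\mu$ is the Möbius function of the subgroup lattice. (In a $p$-group, the Möbius function of an interval $[H,H']$ vanishes unless $H$ is normal in $H'$.) In particular $\tilde B/B$ is finite and killed by $|\Pi|$.

If $a(o)$ denotes the product of the weights on an orbit $o$, then, as formal series,
$$\sum_{j\ge0}\mathrm{Sym}^jY\quad\text{has marks}\quad\prod_{o\in H\backslash Y}(1-a(o))^{-1}.\tag{3}$$

For a function $v$ on $R(P)$, define a family $\mathbf w(v)$ using the transfer:
$$\mathbf w(v)_{V/U}=\sigma^k\,\mathrm{ver}_V^U(v_V),\qquad [V:U]=p^k.$$
We use the same definition with $P,V,U$ replaced by their products with an abelian pro-$p$ group $Z$. The transfer on $Z$ is then the $p^k$-th power.

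The next lemma is a form of the Möbius–Wall congruence of [23].

**Lemma 2.4**

*For every square matrix $\Theta$ over $O[P][[Z]]$ we have $\mathbf w(\mathrm{Det}\,\Theta)\in B[[Z]]$.*

**Proof**

We may assume that $Z$ is finite and absorb it into $P$. Write $\Theta=1-y$. Adjoin a variable $X$, on which the transfer acts by $X\mapsto X^{p^k}$. The components of $\mathbf w(\mathrm{Det}(1-yX))$ are polynomials in $X$, so it suffices to show that this family lies in $B[[X]]$.

In $K_1(O[P][[X]])$, the matrix $1-yX$ is a convergent product of $\mathbf Z_p$-powers of elements $1-\zeta hX^n$, with $h\in P$ and $\zeta$ a Teichmüller unit. For such an element the component at $V/U$ is
$$\prod\Big(1-(\zeta X^n)^{p^{j+k}}\,\mathrm{ver}_V^U(x^{-1}h^{p^j}x)\Big).$$
The product is over the orbits $\langle h\rangle xV$ in $P/V$, and $p^j$ is the length of the orbit. Let $p^e$ be the order of $h$ in $\Pi$. By the orbit formula for the transfer, this product is the inverse of (3) for $Y=\Pi/\langle h\rangle$, with weights $(\zeta X^n)^{p^e}xh^{p^e}x^{-1}$. □

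**Proposition 2.5**

*Let $v$ be an $\Omega_E$-equivariant function on $R(P)$. Suppose that*

*(a) $v_V\in O[V^{ab}]^*$ for all $V\subseteq P$;*

*(b) whenever $U$ is normal in $P'\subseteq P$, the restriction of $v$ to $P'$ satisfies $\mathbf w(v)\in B$.*

*Then $v\in\mathrm{Det}(O[P]^*)$.*

**Proof**

Let $\Phi(\sum a_hh)=\sum\sigma(a_h)h^p$ and $\mathcal L=(1-\Phi/p)\log$. Regard $\log v$ as an $E$-linear combination of conjugacy classes, and write $\mathcal L(v)=\sum t(h)h$. Comparing the orbits of $h$ and $h^p$ on $P/V$ gives the restriction formula (cf. [21] Theorem 6.8)
$$\mathcal L(v|_V)=\sum_h\ \sum_{\langle h\rangle xV}\sigma^j(t(h))\;x^{-1}h^{p^j}x,\tag{4}$$
where again $p^j$ is the length of the orbit.

*Step 1: $t(g)\in O$ if $g\neq1$ is central.* Take $U=A=\langle g\rangle$. Then $B$ is the Burnside ring of $\Pi$ tensored with $O[A]$. Define a map on $B[1/p]$ by
$$\mathrm{orb}_H(Y\otimes r)=\sum_{o\in H\backslash Y}\Phi^{k(o)}r,\qquad |o|=p^{k(o)}.$$
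Let $p^{e(h)}$ be the order of $h$ in $\Pi$. Formula (4) gives
$$\mathcal L(\mathbf w(v)_H)=\mathrm{orb}_H\Big(\sum_h\Pi/\langle h\rangle\otimes\Phi^{e(h)}(t(h)h)\Big).$$
The coefficient of the free orbit on the right is $\sum_{h\in A}t(h)h$.

Work modulo $E\cdot1\subset E[A]$, so that $\Phi$ is nilpotent. The map orb is the mark homomorphism plus terms involving $\Phi$. It therefore has a left inverse which is a polynomial in $\Phi$ with rational matrices as coefficients. So it suffices to show that $(\mathcal L(x_H))_H\in\mathrm{orb}(B)$ modulo $E\cdot 1$ for all $x\in B^*$.

We may assume that $x=1-y$ with $y$ in the maximal ideal. Put $\Phi X=X^p$. In $B[[X]]$, the element $1-yX$ is a convergent product of $\mathbf Z_p$-powers of series (3) having a constant weight $z=\zeta aX^n$. Applied to such a series, $\mathcal L$ gives $\mathrm{orb}(Y\otimes\sum_{p\nmid i}z^i/i)$. Hence
$$\mathcal L(1-y_HX)=\mathrm{orb}_H(\mathcal P)\quad\text{for some }\mathcal P\in B[[X]].$$
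The coefficients on the left tend to zero. The left inverse shows that those of $\mathcal P$ do too, modulo $E\cdot1$. Now put $X=1$.

*Step 2: all $t(g)$ lie in $O$.* For $g\ne1$ use descending induction on the order of $g$. Let $V$ be its centraliser. By (4), the coefficient of $g$ in $\mathcal L(v|_V)$ is $t(g)$ plus terms coming from elements of larger order. Step 1, applied to $V$, gives $t(g)\in O$. Finally $t(1)\in O$, because $\sum t(h)=\mathcal L(v(1))$ is integral.

*Step 3.* By [21] Theorem 6.6, an integral combination of classes lies in $\mathcal L(\mathrm{Det}\,O[P]^*)$ as soon as its image in $O[P^{ab}]$ lies in $\mathcal L(O[P^{ab}]^*)$. This condition holds by (a). Since $1-\Phi/p$ is injective, after dividing $v$ by a determinant we may assume that its values are roots of unity. Conditions (a) and (b) persist, by Lemma 2.4.

Each $v_V$ is now a root of unity in $O$ times a group element ([21] Theorem 7.3). After a further division we have $v_P=1$. Suppose that $v_V=1$ and that $U$ has index $p$ in $V$. Then $v_U$ has augmentation $1$, so it is a group element. By (b) and (2), $v_U-1$ is a trace from $V/U$, so its coefficient at the identity is divisible by $p$. Hence $v_U=1$. By induction all $v_V$ are trivial, and so $v=1$. □

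## 3 The invariant $T\Omega(L/K,1)$ for totally real fields

**3.1** Let $\Gamma$ be the Galois group of the $\mathbf Z_p$-extension of $\mathbf Q$, and $\kappa:\Gamma\to1+2p\mathbf Z_p$ its cyclotomic character. Let $F$ be totally real, and $S$ a finite set of finite primes containing those above $p$. A homomorphism $\Omega_F\to\mathcal G$ is *even* if it kills all complex conjugations.

For an even homomorphism which is unramified outside $S$, not necessarily surjective, put
$$C_S(\mathcal G)=R\Gamma_c(\mathcal O_{F,S},\mathbf Z_p[[\mathcal G]](1)).$$
Here $\Omega_F$ acts on the group-ring by inverse right multiplication. As in [4], $R\Gamma_c$ is the shifted cone of the restriction map to $S$ and the real places. This complex is represented by free modules in degrees $1,2,3$, and it admits a basis. It is compatible with change of coefficients and with Shapiro's lemma.

**Definition 3.2** *The function $f_b$*

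Let $L/K$ be a Galois extension of totally real fields with group $G$, unramified outside $S$. Assume for this definition that all characters of $G$ are virtual permutation characters. Let $\mathcal U$ be the group of totally positive units of $L$. Consider the complexes, in degrees $1,2,3$,
$$M_\infty:\ \mathcal U\otimes\mathbf R\xrightarrow{\log}L\otimes\mathbf R\xrightarrow{\mathrm{Tr}}\mathbf R,\qquad M_p:\ \mathcal U\otimes\mathbf Q_p\xrightarrow{\log_p}L\otimes\mathbf Q_p\xrightarrow{0}\mathbf Q_p.$$
The first is acyclic. The global and local Kummer maps induce a map of mapping cones. Together with the trace on $H^3$, this gives a quasi-isomorphism $M_p\simeq C_S(G)\otimes\mathbf Q_p$.

Choose a basis $e$ of the graded $\mathbf Q[G]$-module which underlies both complexes, and a basis $b$ of $C_S(G)$. Put
$$f_b(\rho)=[e:b](\rho)\cdot\frac{L_S^*(1,\rho)}{\tau(M_\infty,e)(\rho)}.$$
The fraction is rational by the class number formula. Written out for this motive, the definition in [4] says that $T\Omega(L/K,1)$ lies in $K_0(\mathbf Z[G],\mathbf Q)$ and that its $p$-component is represented by $f_b^{\pm1}$ (cf. [7], [18]).

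We fix the signs so that the cyclotomic Bockstein map $H^2\to H^3$, with respect to the parameter $s-1$, is the trace. Other sign conventions for the maps above multiply $f_b$ by a determinant, and possibly by $(-1)^{\langle\rho,1\rangle}$. The latter function is not a determinant for a biquadratic extension at $p=2$ ([25] Proposition 2.5). Theorem 7.1 and the known abelian case [5] therefore confirm that our normalisation is the one in [4].

**Conjecture 3.3** (Burns and Flach)
$$T\Omega(L/K,1)=0.$$

**3.4** *The function $u_b$*

Now let $G$ be arbitrary. Regard the $p$-adic L-function $L_{p,S}(\rho)$ as a quotient of measures on $\Gamma$. Its value at $\kappa^k$ is $L_S(1-k,\rho)$ for positive $k$ divisible by $2(p-1)$. For abelian $G$ these functions are the components of the Deligne–Ribet pseudomeasure $\zeta_S$ [15], whose Euler factors are $1-\mathrm{Fr}_v/Nv$.

We use the abelian equivariant main conjecture in the following form.

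**Theorem 3.5** ([11], [12], [19])

*If $G$ is abelian, then $C_S(G\times\Gamma)$ is acyclic over the total quotient ring, and $\zeta_S/\tau(C_S(G\times\Gamma),b)\in\mathbf Z_p[[G\times\Gamma]]^*$.*

For odd $p$ this is proved in [19]. For all $p$ it is due to Kurihara (see [12] §1.2), and it follows from [12] Theorem 1 as follows. That theorem says that, for an abelian CM extension $H/K$, the Stickelberger element generates the Fitting ideal of the minus quotient of the Ritter–Weiss module. The $p$-completion of this module is the top cohomology of a two-term complex dual to the smoothed $R\Gamma_c(\mathcal O_{H,S},\mathbf Z_p)$ ([6] §2). Take $H=L(\mu_{p^n})$, pass to the limit, cancel the smoothing factors, and twist by the cyclotomic character.

For arbitrary $G$, choose a basis $b$ of $C_S(G\times\Gamma)$ and put
$$U_b(\rho)=L_{p,S}(\rho)/\tau(C_S(G\times\Gamma),b)(\rho).$$
By Brauer induction and Theorem 3.5, this is a unit measure on $\Gamma$. Let $u_b(\rho)$ be its value at the trivial character. Modulo determinants, $u_b$ is independent of $b$ and $S$. It is compatible with induction and inflation.

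The ratio $f_b/u_b$ is independent of $b$ and $S$, and is also compatible with induction and inflation. Its value at $\mathrm{Ind}_H^G1$ therefore depends only on $F=L^H$ and $p$. We call this value $c(F)\in\mathbf Q_p^*$.

**Lemma 3.6**

*If Leopoldt's conjecture holds for $F$ at $p$, then $c(F)=1$. In particular this is so if $F$ is abelian over $\mathbf Q$.*

**Proof**

Replace the zero map in $M_p$ by the trace. The resulting complex $M_p'$ is acyclic, and $\tau(C_S(\Gamma),b)$ has residue $\tau(M_p',b)$ at $s=1$. Colmez's formula [10] says that the residue of the $p$-adic zeta function, divided by $\tau(M_p',e)$, equals $\zeta^*_{F,S}(1)/\tau(M_\infty,e)$. Hence $u_b(1)=f_b(1)$. The last assertion is Brumer's theorem. □

## 4 A refined class number formula at $s=1$

**Definition 4.1** Let $F$ be totally real of degree $d$, and let $S$ be the set of primes above $p$. Fix a $\mathbf Z$-basis $\omega_1,\dots,\omega_d$ of $\mathcal O_F$ consisting of totally positive elements. We use it for coordinates on $F\otimes\mathbf R$ and $F\otimes\mathbf Q_p$.

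For a finite set $\Sigma$ of primes not above $p$ we write:

- $\mathcal X_\Sigma$ for the Galois group of the maximal totally real abelian pro-$p$ extension unramified outside $S\cup\Sigma$;
- $\mathcal U_\Sigma$ for the group of totally positive $\Sigma$-units, with $\mathcal U=\mathcal U_\emptyset$;
- $h_\Sigma$ for the narrow class number of $\mathcal O_{F,\Sigma}$.

Orient $\mathcal U$ by the condition $\det(\log u_1,\dots,\log u_{d-1},1)>0$. For ordered $\Sigma$, orient $\mathcal U_\Sigma$ using the sequence $0\to\mathcal U\to\mathcal U_\Sigma\to\mathbf Z^\Sigma$.

Fix $m,n\ge1$ and put $A_0=(\mathbf Z/p^m)[T]/(T^{n+1})$. Let $N\ge m+2$ be so large that, in $A_0$,
$$(1+T)^{p^N}=1,\qquad\sum_{0\le j<p^N}(1+T)^{aj}=0\quad\text{for all }a.$$
An *admissible datum* consists of:

(i) primes $\Sigma=\{q_0,\dots,q_{n-1}\}$ with $Nq\equiv1$ modulo $p^N$, such that $D=\mathcal X_\emptyset/\langle\mathrm{Fr}_q:q\in\Sigma\rangle$ is finite;

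(ii) a homomorphism $\ell:\mathcal X_\Sigma\to\mathbf Z/p^N$.

Let $g_q$ generate the inertia group at $q$, and put $g_0=g_{q_0}$. Define
$$\Psi:\mathcal X_\Sigma\to A_0[D]^*,\qquad\Psi(g)=\bar g\,(1+T)^{\ell(g)}.$$
Put $\ell_q=-\ell\circ\mathrm{rec}_q:F_q^*\to\mathbf Z/p^N$, and lift its restriction to $\mathcal U_\Sigma$ to a homomorphism into $\mathbf Z_p$. For an oriented basis $\gamma_1,\dots,\gamma_{d+n-1}$ of $\mathcal U_\Sigma$, put
$$\mathrm{Reg}=\det\big(\log_p\gamma_j,\ \ell_{q_1}(\gamma_j),\dots,\ell_{q_{n-1}}(\gamma_j)\big)_j,\qquad \mathcal R=\frac{h_\Sigma\,\mathrm{Reg}}{|D|}\prod_{v\in S}\Big(1-\frac1{Nv}\Big).$$
Write $N_D$ for the sum of the elements of $D$.

**Theorem 4.2**

*For an admissible datum we have $\mathcal R\in\mathbf Z_p$ and*
$$\Psi\big((g_0-1)\zeta_{S\cup\Sigma}\big)=\pm\,\ell(g_0)\,\mathcal R\,N_D\,T^n.$$
*The sign depends only on $d$ and $n$.*

The group $D$ is essential here. Its order is large when $N$ is large, so the formula would lose its content after augmentation. In the rest of this section all signs depend only on $d$ and $n$.

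**4.3** *The pole of the Shintani cocycle*

Let $\mathcal O_p=\mathcal O_F\otimes\mathbf Z_p$, and let $\mathcal M=\mathbf Z_p[[\mathcal O_p]]$ be its ring of measures. The augmentation ideal $I$ is generated by the regular sequence $1-[\omega_i]$. The open sets $1-[x]\ne0$, for totally positive $x\in F\cap\mathcal O_p$, cover the complement of $V(I)$ in $\mathrm{Spec}\,\mathcal M$. Let $\check C^\bullet$ be the Čech complex of this cover.

The only cohomology of $\mathcal M\to\check C^\bullet$ is $H^d_I(\mathcal M)$, which occurs at $\check C^{d-1}$. Let $\mathcal E\subset\check C^{d-1}$ consist of the cocycles whose class is a $\mathbf Z_p$-multiple of $\mathfrak e=1/\prod(1-[\omega_i])$. We obtain an exact sequence of torsion-free $\mathbf Z_p$-modules
$$0\to\mathcal M\to\check C^0\to\dots\to\check C^{d-2}\to\mathcal E\to\mathbf Z_p\to0.\tag{5}$$
The group $\mathcal U_{(p)}$ of totally positive elements of $F\cap\mathcal O_p^*$ acts on (5), and multiplies $\mathfrak e$ by the inverse of the norm. We twist all its actions by the norm. Then (5) defines a class $\varepsilon\in H^d(\mathcal U_{(p)},\mathcal M)$.

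Let $\mathcal S$ be the module of $\mathbf Z_p$-valued Schwartz functions on the finite adèles of $F$ away from $p$. Let $\mathcal S_0$ be the kernel of the Haar integral $\mathrm{vol}:\mathcal S\to\mathbf Z_p$. For $\phi\in\mathcal S$ put
$$\mathrm{Sh}(\phi)(x_1,\dots,x_d)=\mathrm{sgn}\det(x)\sum_{y\in F\cap\mathcal O_p\cap C(x)}\phi(y)[y],$$
summed as a rational function. Here $C(x)$ is the cone spanned by the $x_i$, with its boundary faces chosen by Colmez's perturbation along a real coordinate axis. This is an equivariant cocycle [9].

If $\phi$ is periodic under the $Mx_i$, with $M$ an integer prime to $p$, then the sum is $\prod(1-[Mx_i])^{-1}$ times a sum over a parallelotope. So the cocycle lies in $\check C^{d-1}$. Taking $x=\omega$, the sum over the parallelotope has augmentation $M^d\mathrm{vol}(\phi)$. Hence $\mathrm{Sh}(\phi)$ has class $\mathrm{vol}(\phi)\mathfrak e$.

Consequently, for a subgroup $\mathcal G\subseteq\mathcal U_{(p)}$ and a $\mathbf Z_p[\mathcal G]$-module $A$, cap product with $\varepsilon$ factors, up to sign, as
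$$H_d(\mathcal G,A)\xrightarrow{\ \delta\ }H_{d-1}(\mathcal G,\mathcal S_0\otimes A)\xrightarrow{\ \partial\ }H_0(\mathcal G,\mathcal M\otimes A).\tag{6}$$
Here $\delta$ is the connecting map for vol, and $\partial$ is induced by Sh and (5).

**Lemma 4.4**

*Let $\gamma_1,\dots,\gamma_d\in\mathcal U_{(p)}$, and let $W\subseteq\mathcal O_p^*$ be a compact open set stable under them. The integral of $N(y)^{-1}$ over $W$ against $\varepsilon(\gamma_1\wedge\dots\wedge\gamma_d)$ is*
$$\pm\,\mathrm{vol}(W)\det(\log_p\gamma_j).$$

**Proof**

Both sides are multilinear in the $\gamma_j$ and additive in $W$. So we may assume that $W=a+p^k\mathcal O_p$ and $\gamma_j\in1+p^k\mathcal O_p$, with $k\ge2$. The discrete group $\mathfrak A=p^k\mathcal O_p\rtimes\langle\gamma_j\rangle$ acts on (5), with translations acting by multiplication in $\mathcal M$. Thus $\varepsilon$ extends to $\mathfrak A$.

The group $\mathfrak A$ also acts on the open polydisc in $F\otimes\mathbf C_p$ with centre $a$ and radius $|p|^{k-2}$. The de Rham complex $\Omega^\bullet$ of this polydisc resolves $\mathbf C_p$. Its dual therefore defines a class $\varepsilon_{dR}\in H^d(\mathfrak A,(\Omega^d)^*)$. Integration over $W$ gives an equivariant map $\mathcal M\to(\Omega^d)^*$, through which we regard $\varepsilon$ as a class in the same group.

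Let $\mathbf Z^d\subset\mathfrak A$ be generated by the translations $t_i$ by $p^k\omega_i$. On analytic functions we have
$$t_i-1=\exp(p^k\partial_i)-1,$$
which is $\partial_i$ times an invertible power series in $\partial_i$. The Koszul complex of the $t_i-1$ is therefore isomorphic to the de Rham complex. Hence $H^i(\mathbf Z^d,(\Omega^d)^*)$ vanishes for $i<d$, and for $i=d$ it is dual to $\mathbf C_p\,dx_1\cdots dx_d$. Two applications of the Hochschild–Serre spectral sequence show that restriction from $\mathfrak A$ to $\mathbf Z^d$ is injective on $H^d$.

We compare the two classes on $t_1\wedge\dots\wedge t_d$ and the form $dx_1\cdots dx_d$. Since
$$\mathfrak e=\sum_{y\bmod p^k}[y]\Big/\prod_i(1-[p^k\omega_i]),$$
the class $\varepsilon$ gives $\pm1$. In general, if a group translates functions $f_1,\dots,f_d$ by constants, then $\varepsilon_{dR}$ evaluates on $df_1\cdots df_d$ to plus or minus the determinant of those constants. So $\varepsilon_{dR}$ gives $\pm p^{kd}$, and $\varepsilon=\pm\mathrm{vol}(W)\,\varepsilon_{dR}$.

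Finally, apply the same rule to the coordinates $f_i$ of $\log_p(x/a)$. They satisfy $df_1\cdots df_d=dx_1\cdots dx_d/N(x)$, and $\gamma_j$ translates them by $\log_p\gamma_j$. □

**4.5** *Proof of Theorem 4.2*

*Smoothing.* Fix representatives $\mathfrak a$, prime to $p\Sigma$, of the narrow class group of $\mathcal O_{F,\Sigma}$. Choose a prime $\mathfrak c$ of degree one and large norm whose Frobenius is very close to $g_0$ in the maximal abelian extension unramified outside $S\cup\Sigma\cup\infty$. Then $\mathfrak c$ is narrowly principal, $N\mathfrak c\equiv1$ modulo $p^N$, and by continuity
$$\Psi((1-g_0)\zeta_{S\cup\Sigma})=\Psi((1-\mathrm{Fr}_{\mathfrak c})\zeta_{S\cup\Sigma}).$$
Put $\Sigma'=\Sigma\cup\{\mathfrak c\}$. For $q\in\Sigma'$ put $\psi_q=(1+T)^{\ell_q}$, where $\ell_{\mathfrak c}=-\ell(g_0)\mathrm{val}_{\mathfrak c}$. Let $\mathcal U_{\Sigma'}$ act on $A_0$ through $\prod\psi_q$. Let $\Psi_p$ be the inverse of $\Psi\circ\mathrm{rec}$ on $\mathcal O_p^*$. The product formula shows that integration against $\Psi_pN^{-1}$ over $\mathcal O_p^*$ is invariant under $\mathcal U_{\Sigma'}$.

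Suppose that $\phi$ has component $1_{\mathcal O_{\mathfrak c}}-N\mathfrak c\cdot1_{\mathfrak c}$ at $\mathfrak c$, and is standard at the other primes of the same residue characteristic. By Cassou-Noguès [8], $\mathrm{Sh}(\phi)(x)$ lies in $\mathcal M$ whenever the $x_i$ are algebraic integers prime to $\mathfrak c$. Its moments are the values at negative integers of the zeta function of the cone.

These $x_i$ define a subcover which is stable under $\mathcal U$. On it, the complex of $\mathcal M$-valued cochains is a resolution of $\mathcal M$ mapping to the Čech complex. Hence, for $\mathcal U$-invariant $\phi$, the class $\partial([\mathcal U]\otimes\phi)$ is plus or minus the value of $\mathrm{Sh}(\phi)$ on the fundamental cycle of $\mathcal U$. This value is the measure of a signed fundamental domain for $\mathcal U$ ([16], [9]).

Modulo $p^m$, the component at $\mathfrak c$ is $1_{\mathcal O^*_{\mathfrak c}}$. Summing over narrow ideal classes and letting the weight $k$ tend to zero, we obtain
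$$\Psi((1-g_0)\zeta_{S\cup\Sigma})=\pm\sum_{\mathfrak a}\Psi(\mathfrak a)^{-1}\int_{\mathcal O_p^*}\Psi_pN^{-1}\;d\,\partial\big([\mathcal U]\otimes\phi_{\Sigma'}\otimes N\mathfrak a\,1_{\mathfrak a}\big).\tag{7}$$
Here $N\mathfrak a\,1_{\mathfrak a}$ is a function away from $p\Sigma'$, of volume one. The function $\phi_{\Sigma'}$ is the sum of the translates of $\bigotimes_{q\in\Sigma'}\psi_q1_{\mathcal O_q^*}$ over representatives of $\mathbf Z^{\Sigma'}/\mathrm{val}(\mathcal U_{\Sigma'})$, which we take to be zero at $\mathfrak c$.

*The local cocycles.* Let $F_q^*$ act on $A_0$-valued Schwartz functions on $F_q$ by $(\gamma\phi)(y)=\psi_q(\gamma)\phi(y/\gamma)$. Define cocycles
$$z_q(\gamma)=\psi_q\cdot(1_{\mathcal O_q}-1_{\gamma\mathcal O_q}),\qquad z_q'(\gamma)=z_q(\gamma)-(1-\gamma)1_{\mathcal O_q}.$$
They have the following properties:

- $\mathrm{vol}(z_q)=0$, by the choice of $N$;
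- $z_q'$ takes values divisible by $T$;
- $\mathrm{vol}(z'_q)\equiv T\ell_q$ modulo $T^2$.

The translates of $\bigotimes\psi_q1_{\mathcal O_q^*}$ span a free $A_0[\mathbf Z^{\Sigma'}]$-module of rank one. The cup product $z=\bigcup_{q\in\Sigma'} z_q$ is inflated from the standard generator of its top cohomology. Hence $[\mathcal U]\otimes\phi_{\Sigma'}$ has image $\pm z\cap[\mathcal U_{\Sigma'}]$ in the homology of $\mathcal U_{\Sigma'}$.

Number the primes of $\Sigma'$ from $1$ to $n+1$, with $q_0$ last. Since $T^{n+1}=0$, we have $z_1'\cup\dots\cup z'_{n+1}=0$. Telescoping shows that $z$ is the coboundary of
$$\sum_i\pm\,z_1'\cup\dots\cup z_{i-1}'\cup1_{\mathcal O_i}\cup z_{i+1}\cup\dots\cup z_{n+1}.$$
Only the last term has non-zero volume, and that volume is $\pm T^n\ell_1\cup\dots\cup\ell_n$. Capping with $\ell_{\mathfrak c}$ takes $[\mathcal U_{\Sigma'}]$ to $\pm\ell(g_0)[\mathcal U_\Sigma]$. So the class to which $\partial$ is applied in (7) is
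$$\pm\,\delta\big(T^n\ell(g_0)\,\xi\big),\qquad\xi=(\ell_{q_1}\cup\dots\cup\ell_{q_{n-1}})\cap[\mathcal U_\Sigma].$$

*Conclusion.* By (6), the integrals in (7) are integrals against $T^n\ell(g_0)\,\varepsilon(\xi)$. Only the reduction of $\Psi$ modulo $T$ now matters. The chosen lifts of the $\ell_q$ lift $\xi$ to $H_d(\mathcal U_\Sigma,\mathbf Z_p)$. By Lemma 4.4, a fibre $W$ of the map $\mathcal O_p^*\to D$ contributes $\pm\mathrm{vol}(W)\,\mathrm{Reg}\in\mathbf Z_p$.

The pairs $(\mathfrak a,y)$, with $y\in\mathcal O_p^*$, are equidistributed in $D$. Their total volume is $h_\Sigma\prod_{v\in S}(1-1/Nv)$. So each element of $D$ receives the coefficient $\pm\mathcal R$. □

## 5 The constant $c(F)$

We keep the notation of §4 and compute the same element from the complex $C_{S\cup\Sigma}$.

Put $\mathcal N=\ker(\log_p:\mathcal U_\Sigma\otimes\mathbf Z_p\to F\otimes\mathbf Q_p)$. Since $D$ is finite, $\log_p$ has rank $d$ and $\mathcal N$ has rank $n-1$. Thus Reg depends only on the restrictions of the $\ell_{q_i}$ to $\mathcal N$.

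**Proposition 5.1**

*There is an integer $t$, depending only on $F$ and $p$, with the following property. For each admissible datum there are $\lambda_i:\mathcal N\to\mathbf Q_p$ with $\lambda_i\equiv\ell_{q_i}$ modulo $p^{N-t}$ and*
$$\Psi\big((g_0-1)\zeta_{S\cup\Sigma}\big)=\pm\Big(\ell(g_0)\,c(F)^{-1}\mathcal R_\lambda\prod_{q\in\Sigma}Nq^{-1}\Big)N_D\,T^n.$$
*Here $\mathcal R_\lambda$ is $\mathcal R$ formed with the $\lambda_i$, and $\ell(g_0)$ is lifted to $\mathbf Z_p$. The bracket lies in $\mathbf Z_p$. The sign depends only on $d$, $n$ and an auxiliary integer $r$, which may be taken to be any sufficiently large integer.*

**Proof**

*The complexes.* Let $\mathcal G$ be the image of $\mathcal X_\Sigma$ in $\Gamma\times D\times\mathbf Z/p^N$, and put $\Lambda=\mathbf Z_p[[\mathcal G]]$. Represent $C_{S\cup\Sigma}(\mathcal G)$ by a free complex $P^1\to P^2\to\Lambda$, with $P^1$ of rank $r$. The last map has image the augmentation ideal.

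By local duality, $R\Gamma(F_q,\Lambda(1))[-1]$ is the chain complex of the tame pro-$p$ Galois group of $F_q$. It has the form $K_q:\Lambda\rho_q\to\Lambda s_q\oplus\Lambda t_q\to\Lambda$, with
$$\partial s_q=\mathrm{Fr}_q-1,\qquad\partial t_q=g_q-1,\qquad\partial\rho_q=(1-g_q)s_q+\Big(\mathrm{Fr}_q-\sum_{0\le j<Nq}g_q^j\Big)t_q.$$
Choose chain maps $K_q\to P^\bullet$ representing the canonical maps, and use the same letters for the images. Use $K_{q_0}$ to choose the basis in degree 3.

The map $\bigoplus_\Sigma H^0(F_q,\mu_p)\to H^1_c(\mathcal O_{F,S\cup\Sigma},\mu_p)$ is injective, because $S$ is not empty. So the $\rho_q$ extend to a basis $\rho_q,x_j$ of $P^1$. By Theorem 3.5 we can choose the basis of $P^2$ so that the resulting basis $b$ has torsion $\zeta_{S\cup\Sigma}$. Then $u_b(1)=1$, and the class number formula gives
$$c(F)=f_b(1)=\pm[e:b]\,h_\emptyset\prod_{v\in S\cup\Sigma}(1-1/Nv).\tag{8}$$
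Here $e$ consists of an oriented basis of $\mathcal U$, the $\omega_i$, and $1$.

*The leading term.* Lift $\ell(\mathrm{Fr}_q)$ and $\ell(g_q)$ to $\mathbf Z_p$, and put $w_q=\ell(\mathrm{Fr}_q)t_q-\ell(g_q)s_q$. We have $\Psi(\partial\rho_q)\equiv Tw_q$ modulo $T^2$. By (1),
$$\Psi((g_0-1)\zeta_{S\cup\Sigma})=\pm T^n\det(\partial x_j,\,w_q,\,t_{q_0}),$$
where the determinant may be computed in $\mathbf Z_p[D]$. Over that ring all its columns are killed by $\partial$. By Cramer's rule, the determinant is killed by the augmentation ideal. It therefore equals $N_D\Delta/|D|$, where $\Delta\in\mathbf Z_p$ is its augmentation.

*Evaluation of $\Delta$.* Extend scalars to $\mathbf Z_p$. Degree 3 then splits off, and we discard it. In the cone of $\bigoplus K_q\to P^\bullet$, cancel the two copies of each $\rho_q$. What remains is a complex
$$P_\Sigma:\ \langle x_j,s_q,t_q\rangle\longrightarrow P^2.$$
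Define $\lambda_i$ on its first term by $s_{q_i}\mapsto\ell(\mathrm{Fr}_{q_i})$ and $t_{q_i}\mapsto\ell(g_{q_i})$, and by zero on the other basis vectors. Expanding along the rows $\lambda_i$ gives
$$\Delta=\pm\,\ell(g_0)\det(\partial,\lambda_1,\dots,\lambda_{n-1}).$$

The complex $P_\Sigma$ computes cohomology with no support condition at $\Sigma$. Its $H^1$ consists of the elements of $\mathcal O_{F,\Sigma}^*\otimes\mathbf Z_p$ which are locally trivial at $S$ and at infinity. This lattice contains $p^t\mathcal N$, where $p^t$ kills the torsion of $\mathcal O_p^*\otimes\mathbf Z_p$. The connecting map to $H^2(K_q)=F_q^*\,\hat\otimes\,\mathbf Z_p$ is localisation, up to a universal sign. After adjusting that sign, $\lambda_i\equiv\ell_{q_i}$ on $\mathcal N$ modulo $p^{N-t}$.

Rationally, the Kummer maps identify $P^\bullet$ with
$$\mathcal U_\Sigma\otimes\mathbf Q_p\xrightarrow{(\log_p,\ \mathrm{val})}(F\otimes\mathbf Q_p)\oplus\mathbf Q_p^\Sigma.$$
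This complex contains the first two terms of $M_p$, with acyclic quotient. The map from $\bigoplus K_q$ becomes the inclusion of $\mathbf Q_p^\Sigma$, and $P_\Sigma$ becomes $\mathcal U_\Sigma\otimes\mathbf Q_p\to F\otimes\mathbf Q_p$.

We now compare bases. Since $\partial\rho_q=(1-Nq)t_q$, the complex $K_q$ contributes $(Nq-1)^{-1}$. The passage from $\mathcal U$ to $\mathcal U_\Sigma$ contributes the inverse of $[\mathbf Z^\Sigma:\mathrm{val}\,\mathcal U_\Sigma]=h_\emptyset/h_\Sigma$. Hence
$$\det(\partial,\lambda_1,\dots,\lambda_{n-1})=\pm[e:b]^{-1}\,\frac{h_\Sigma}{h_\emptyset}\,\mathrm{Reg}_\lambda\prod_{q\in\Sigma}(Nq-1)^{-1}.$$
All these comparisons are made on complexes, whose ranks depend only on $d,n,r$. The signs therefore do not involve the ranks of the cohomology groups. Substituting (8) completes the proof. □

**Lemma 5.2**

*Let $\delta$ be the Leopoldt defect of $F$, and let $n\ge\delta+1$. For all large $N$ there is an admissible datum for which the valuations of $\ell(g_0)$, $\mathcal R$ and $\det(\ell_{q_i}|_{\mathcal N})$ are bounded independently of $N$.*

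**Proof**

Let $\mathfrak G$ be the narrow ray class group of conductor $p^\infty$ modulo $\Sigma$, and let $\overline{\mathcal U}_\Sigma$ be the closure of $\mathcal U_\Sigma$ in $\mathcal O_p^*$. Then $|\mathfrak G|=h_\Sigma[\mathcal O_p^*:\overline{\mathcal U}_\Sigma]$. It follows that $\mathcal R/\det(\ell_{q_i}|_{\mathcal N})$ has the same valuation as
$$|(\overline{\mathcal U}_\Sigma)_{tors}|\cdot|\mathfrak G|/|D|.$$
This valuation is bounded in terms of $F$ and $p$. So it suffices to bound the other two.

First let $n=\delta+1$. Let $\epsilon_1,\dots,\epsilon_\delta$ be a basis of the kernel of $\log_p$ on $\mathcal U\otimes\mathbf Z_p$. By Kummer theory, the Galois group of $F(\mu_{p^N},\mathcal U^{1/p^N})/F(\mu_{p^N})$ contains $p^a\mathrm{Hom}(\mathcal U,\mu_{p^N})$, with $a$ independent of $N$. Chebotarev's theorem then gives primes $q_0,\dots,q_\delta$, of norm $1$ modulo $p^N$, with surjective power residue symbols $\log_q:(\mathcal O_F/q)^*\to\mathbf Z/p^N$ such that
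$$\log_{q_i}\epsilon_j=p^a\delta_{ij}\quad(i\ge1),\qquad\log_{q_0}\epsilon_j=-p^a.$$
For each of these conditions, the Frobenius elements of the primes satisfying it are dense in an open subset of $\mathcal X_\emptyset$. This group has rank $\delta+1$, so we can choose the $\mathrm{Fr}_{q_i}$ to be independent. Then $D$ is finite, and $\mathcal N$ is spanned by the $\epsilon_j$.

The character $\sum\log_{q_i}$ kills every $\epsilon_j$. By class field theory, twice this character factors through the subgroup of $\mathcal X_\Sigma$ generated by inertia at $\Sigma$. The obstruction to extending it to $\mathcal X_\Sigma$ is killed by the order of the torsion subgroup of $\mathcal X_\emptyset$. So a bounded multiple extends to a character $\ell$, which has the required properties.

To increase $n$, add primes whose Frobenius is very close to $g_0$, as for $\mathfrak c$ in §4.5. Each one leaves $D$ and $h_\Sigma$ unchanged, and multiplies Reg by $\pm\ell(g_0)$. □

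**Theorem 5.3**

*For every totally real field $F$ and every prime $p$ we have $c(F)=1$.*

**Proof**

Let $F_0$ be a real abelian field of the same degree $d$, and fix $n\ge\delta+1$. Given $m$, choose $N$ large. Choose data as in Lemma 5.2 for both $F$ and $F_0$, and use the same $r$ for both.

The coefficient of $N_DT^n$ is well defined modulo $p^m$, and $\mathcal R_\lambda/\mathcal R$ tends to $1$ as $N$ grows. Theorem 4.2 and Proposition 5.1 therefore show that $c(F)$ and $c(F_0)$ are congruent to the same sign modulo $p^{m-m_0}$, with $m_0$ independent of $m$. Hence $c(F)=c(F_0)$, which is $1$ by Lemma 3.6. □

## 6 The function $u_b$ is a determinant

For odd $p$ and vanishing $\mu$-invariant, the result of this section follows from [23] or [20]. We need it without either hypothesis.

**6.1** Let $L/K$ be any Galois extension of totally real fields, with group $G$. Let $C\times P\subseteq G$, with $C$ cyclic of order prime to $p$ and $P$ a $p$-group. Let $F$ be its fixed field, and $\eta:C\to O^*$ a character. For an even $\Omega_F$-module $M$, write $C_S(M)=R\Gamma_c(\mathcal O_{F,S},M(1))$.

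At a real place, the truncation of $R\Gamma(F_v,M(1))$ to degrees $\le1$ is $M\xrightarrow{2}M$. Let $C'_S(M)$ be the cone of the map to $C_S(M)$ from the sum of these truncations, shifted by $-1$. This construction commutes with change of coefficients. It again gives complexes represented in degrees $1,2,3$, and it divides the torsion by $\mathrm{Det}(2)^{[F:\mathbf Q]}$.

Let $\mathfrak o=\mathbf F[[\Gamma]]$ and $\mathcal K=\mathrm{Frac}\,\mathfrak o$, with $\Omega_F$ acting through the inverse of $\eta$ times the tautological character. Put $H^i=H^i(C'_S(\mathcal K))$. These spaces do not change when $S$ is enlarged, since no prime splits completely in the cyclotomic tower. Only $H^1$ and $H^2$ can be non-zero, and they have the same dimension $r$.

An even character $\ell:\Omega_F\to\mathbf Z/p^N$ defines a deformation over $\mathcal K[T]/(T^2)$. After enlarging $S$, this gives a Bockstein map $\beta_\ell:H^1\to H^2$.

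**Lemma 6.2**

*For each $N$, the maps $\beta_\ell$ span $\mathrm{Hom}_{\mathcal K}(H^1,H^2)$.*

**Proof**

Put $\mathcal V=\mathcal K(1)$, and let $\mathcal W=\mathcal V^*(1)$. The space $H^1$ embeds in $H^1(\mathcal O_{F,S},\mathcal V)$. By Poitou–Tate duality, $H^2$ is dual to the subspace of $H^1(\mathcal O_{F,S},\mathcal W)$ consisting of the classes which are trivial at the real places. A non-zero functional on $\mathrm{Hom}(H^1,H^2)$ is thus a tensor $\sum x_i\otimes y_i$. After scaling, we may assume that the $x_i$ and $y_i$ come from classes with coefficients in the $\mathfrak o$-lattices.

Let $\Omega'$ be the Galois group over $F(\eta,\mu_{p^\infty})$ of the maximal extension unramified outside $S\cup\infty$. Restriction to $\Omega'$ is injective on both cohomology groups, because the quotient group is abelian and acts by non-trivial characters. So
$$\mathcal B(g,g')=\sum x_i(g)y_i(g')$$
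is a non-zero bi-additive form on $\Omega'$.

This form is not alternating. If it were, conjugating $g$ in the identity $\mathcal B(g,g')=-\mathcal B(g',g)$ would show that $\Omega_F$ acts on $\mathcal V$ and $\mathcal W$ by the same character, which is false. Choose $g$ with $\mathcal B(g,g)\ne0$, and a sequence of primes $q$ with $\mathrm{Fr}_q\to g$. Then $Nq\to1$, and
$$z_q=\sum_ix_i(\mathrm{Fr}_q)\,y_i(\mathrm{Fr}_q)\big/(\mathrm{Fr}_q|_{\mathcal V}-1)$$
tends to infinity in $\mathcal K$. Choose a large finite set $\Sigma$ of these primes, with $Nq\equiv1$ modulo $p^N$, such that the $z_q$ have distinct negative valuations.

By class field theory, the Galois group of the maximal totally real abelian extension unramified outside $S\cup\Sigma$ has a quotient $(\mathbf Z/p^N)^{|\Sigma|-[F:\mathbf Q]}$. If $\Sigma$ is large enough, it therefore has a character $\ell$ whose reduction $\bar\ell$ modulo $p$ is ramified at some prime of $\Sigma$.

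Lift $x_i$ to $H^1(C'_{S\cup\Sigma}(\mathcal K))$. Its reduction with coefficients in $\mathcal K/\mathfrak o$ comes from the local classes
$$\pm x_i(\mathrm{Fr}_q)/(\mathrm{Fr}_q-1)\in H^0(F_q,(\mathcal K/\mathfrak o)(1)),\qquad q\in\Sigma.$$
Global duality is compatible with local duality, and $y_i$ is unramified at $q$. With suitable generators $g_q$ of inertia, we obtain
$$\sum_i\langle\beta_\ell x_i,y_i\rangle\equiv\sum_{q\in\Sigma}\bar\ell(g_q)\,z_q\pmod{\mathfrak o}.$$
The right side is not in $\mathfrak o$. So no non-zero functional kills all the $\beta_\ell$. □

**Proposition 6.3**

*Let $v(\rho)=u_b(\mathrm{Ind}_{C\times P}^G(\eta\otimes\rho))$, and let $U$ be normal in $P$. Then $\mathbf w(v)\in B$.*

**Proof**

By Lemma 2.4 the assertion is independent of $b$ and $S$. Let $N$ be large. Choose $\ell_1,\dots,\ell_k$ whose Bockstein maps span, as in Lemma 6.2, and enlarge $S$ accordingly. Put $Z=\Gamma\times(\mathbf Z/p^N)^k$, and write $1+T_i$ for the generators of the finite factors.

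Let $U_b$ be the ratio of §3.4 for the $\eta$-component $M=O[P][[Z]]$. By Theorem 3.5, $\mathbf w(U_b)\in\tilde B[[Z]]$. Its augmentation is $\mathbf w(v)$.

*The algebraic congruence.* Represent $C'_S(M)$ by a free complex $P^1\to P^2\to P^3$. Choose $\gamma\ne1$ in $\Gamma$ lying in the image of $\Omega_F$ in $C\times P\times Z$. Then $\gamma-1$ kills $H^3$, so there is a map $h:P^3\to P^2$ with $\partial h=\gamma-1$. Put $\Theta=(\partial,h):P^1\oplus P^3\to P^2$ and $a=\mathrm{rank}\,P^3$. For a suitable basis, the torsion is $\mathrm{Det}(\Theta)/\mathrm{Det}(\gamma-1)^a$. By Lemma 2.4,
$$\theta=\mathbf w(\mathrm{Det}\,\Theta)\in B[[Z]].$$

*The analytic congruence.* For a totally real field $F'$, put $\tilde\zeta_{F'}=2^{-[F':\mathbf Q]}\zeta_{F',S}$. Ritter and Weiss [22] prove the following for every prime $p$. Let $F'/F''$ be a Galois $p$-extension of totally real fields, unramified outside $S$, with group $\Pi'$. Then there is an element $g$ over $F''$, non-trivial in the cyclotomic tower, such that
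$$\sum_{H\subseteq\Pi'}\mu(H)\,\mathrm{ver}_{F'^H}^{F'}\big((1-\mathrm{ver}\,g)\,\tilde\zeta_{F'^H}\big)$$
is a trace for $\Pi'$. The trace is taken in the completed group-ring of the maximal totally real abelian extension of $F'$ unramified outside $S$.

These are the congruences (2). The transfer on $C$ becomes a power of $\sigma$ after applying $\eta$. A suitable power of the transfer of $g$ lies in $\Gamma$. Hence $(1-\gamma')\mathbf w(\tilde\zeta)\in B[[Z]]$ for some $\gamma'\neq1$ in $\Gamma$.

*Division.* We have $\theta\,\mathbf w(U_b)=(\gamma^{|\Pi|}-1)^a\,\mathbf w(\tilde\zeta)$. Let $w$ be the class of $\mathbf w(U_b)$ in $(\tilde B/B)[[Z]]$. Then $(1-\gamma')\theta w=0$.

Write $\mathbf Z_p[[\Gamma]]=\mathbf Z_p[[X]]$ and invert $X$. The ring $(B/|\Pi|)((X))$ is local Artinian with residue field $\mathcal K$, and $1-\gamma'$ is a unit in it. The module $J=(\tilde B/B)((X))$ has finite length $\nu$, independent of $N$. Thus $\theta w=0$.

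Modulo the maximal ideal, $\theta$ is the $|\Pi|$-th power of the determinant of $\Theta$ over $\mathcal K[(\mathbf Z/p^N)^k]$. Up to a unit, this determinant has leading term $\det(\sum T_i\beta_{\ell_i})$. By Lemma 6.2, this is a non-zero form of degree $r$. So the reduction of $\theta$ has order $r|\Pi|$ in the $T_i$.

Put $j=r|\Pi|\nu+1$. For large $N$, the relations $(1+T_i)^{p^N}=1$ hold modulo $(|\Pi|)+(T)^j$. So $\theta w=0$ in $J[T]/(T)^j$. The image of $w$ in a simple quotient of $J$ then vanishes modulo $(T)^{j-r|\Pi|}$. Repeating this along a composition series gives $w\equiv0$ modulo $(T)$. Now put $X=0$. □

**Theorem 6.4**

*For every Galois extension of totally real fields and every prime $p$, we have $u_b\in\mathrm{Det}(\mathbf Z_p[G]^*)$.*

**Proof**

Choose $E$ to contain all roots of unity whose order divides $|G|$ and is prime to $p$. By Taylor's fixed point theorem [26], it suffices to show that $u_b\in\mathrm{Det}(O[G]^*)$.

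The kernel of the decomposition map of $G$ is generated by characters $\mathrm{Ind}(\chi'-\chi'')$, with $\chi'$ and $\chi''$ congruent and one-dimensional ([14] Proposition 1.8). By Theorem 3.5, the reduction of $u_b$ modulo the maximal ideal is trivial on these. So it is a homomorphism from the Brauer characters to $\mathbf F^*$. Every such homomorphism is the reduction of a determinant. After dividing by one, we obtain a function $u'$ with values in the principal units.

By Theorem 3.5 and Propositions 6.3 and 2.5, the restriction of $u'$ to each $p$-elementary subgroup $H$ is a determinant. By the Witt–Berman theorem ([24] §12.6), there is an integer $M$ prime to $p$ such that
$$M=\sum_H\mathrm{Ind}_H^G\,x_H,$$
with $H$ running over such subgroups and $x_H$ realisable over $E$. Determinants are preserved by induction and by twisting with the $x_H$. Hence $u'^M$ is a determinant. Since $u'$ lies in a pro-$p$ group in which the determinants form a closed subgroup, $u'$ is a determinant too. □

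## 7 Conjecture 3.3 for some totally real fields

**Theorem 7.1**

*Let $L/K$ be a Galois extension of totally real number fields with group $G$. Suppose that every character of $G$ is an integral combination of permutation characters. Then*
$$T\Omega(L/K,1)=0\in K_0(\mathbf Z[G],\mathbf R).$$

**Proof**

Fix $p$. By Theorem 5.3, the functions $f_b$ and $u_b$ agree on every $\mathrm{Ind}_H^G1$, and hence on $R(G)$. By Theorem 6.4, $f_b$ is a determinant. So the $p$-component of $T\Omega(L/K,1)$ vanishes for every $p$. □

The hypothesis holds for the symmetric groups $S_n$, the groups $(\mathbf Z/2)\wr S_n$, and their direct products and quotients.

**Corollary 7.2**

*(i) Let $L/K$ be as in Theorem 7.1, and let $K\subseteq F\subseteq F'\subseteq L$ with $F'/F$ Galois. Then $T\Omega(F'/F,1)=0$.*

*(ii) Every finite group is the Galois group of infinitely many extensions of totally real fields for which Conjecture 3.3 holds.*

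*(iii) For $L/K$ as in Theorem 7.1, the conjecture $T\Omega(L/K,0)=0$ is equivalent to the vanishing of the local invariant $T\Omega^{loc}$ attached to $h^0(\mathrm{Spec}\,L)(1)$ in [4] §5.*

**Proof**

Part (i) is the functoriality of the invariant ([4] §4). For (ii), embed the group in some $S_n$, and apply (i) to the infinitely many totally real $S_n$-extensions of $\mathbf Q$. Part (iii) follows from the functional equation identity in [4] §5. □

**7.3** Theorem 7.1 does not include the totally real quaternion fields. Twice the two-dimensional character of $Q_8$ is a virtual permutation character, but the character itself is not. Theorem 5.3 therefore leaves one sign undetermined in that case.
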